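\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\renewcommand\labelenumi{(\roman{enumi})}
\renewcommand\theenumi\labelenumi
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Fock}{\mathfrak{F}}
\newcommand{\ii}{\mathrm{i}}
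\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Inf}{\operatorname{Inf}}

\title[Free isoperimetry and Berry-Esseen bounds]{The isoperimetric inequality for semicircular families and optimal Berry-Esseen bounds for Chebyshev sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the free analogue of the Gaussian isoperimetric inequality. It holds for any number of semicircular variables, half-spaces are extremal, and the profile is that of the three-dimensional sphere. It follows from a functional inequality of Bobkov type, whose cases of equality we determine. As a consequence, every $1$-Lipschitz function of a semicircular family is distributed like a $1$-Lipschitz function of a single semicircular variable, and the same holds asymptotically for strongly log-concave multi-matrix models. This gives a sharp lower bound on the density of noncommutative polynomials. We also prove a dimension-free invariance principle in Kolmogorov distance for Chebyshev sums of degree $r\geq2$ in free variables. Its exponent, $1/(2r)$ in the maximal influence, is optimal for every $r$.
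\end{abstract}

\maketitle

\section{Introduction}

Two properties of Gaussian space underlie much of quantitative probability. Half-spaces solve its isoperimetric problem \cite{ST74,Bor75}, and it is universal for polynomials in independent variables of low influence \cite{MOO10}. In free probability, Gaussian space is replaced by the von Neumann algebra $(\M,\tau)$ of a free semicircular family $s=(s_i)$. The aim of this paper is to establish both properties for $\M$, in a sharp form that does not depend on the number of variables.

As in the work of Banna and Mai on the multivariate free Central Limit Theorem \cite{BM21}, we study joint distributions through the analytic distributions $\mu_F$ of test functions $F=F^*$, such as polynomials and linear matrix pencils. Much is known about how little $\mu_F$ can concentrate: for nonconstant polynomials it has no atoms \cite{SS15,CS16,MSW17}, and its distribution function is H\"older continuous \cite{BM18}. Isoperimetry addresses the opposite question of how far $\mu_F$ can spread out. Here the basic facts are qualitative. The support of $\mu_F$ is connected \cite{PV82,HST06}, also for convex multi-matrix models \cite{GS09}, and for $m\times m$ pencils its components have masses in $\frac1m\Z$ \cite{HST06,AEK20}. Lower bounds on the density matter in random matrix theory, where they delimit the region in which bulk local laws apply \cite{EKN20}.

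Define functions $\V$ and $\I$ on $\R$ by
\begin{equation}\label{eq:profile}
\V(\theta)=\frac{\theta-\sin\theta\cos\theta}{\pi}\qquad\text{and}\qquad \I(\V(\theta))=\sin^2\theta .
\end{equation}
For $0\le\theta\le\pi$, a cap of radius $\theta$ in the sphere $S^3$ has normalized volume $\V(\theta)$ and boundary area $4\pi\sin^2\theta$. Let $\E$ be the Dirichlet form of the free Ornstein-Uhlenbeck semigroup. Our main result, Theorem \ref{thm:Bobkov}, states that every selfadjoint $\theta\in\M$ of finite energy satisfies
\[
\I\big(\tau(\V(\theta))\big)\le \tau(\sin^2\theta)+\tfrac14\,\E(e^{2\ii\theta}).
\]
This is a free counterpart of Bobkov's inequality \cite{Bob97}. Letting $\theta$ approach $\pi q$ for a projection $q$ gives the isoperimetric inequality $\Per(q)\ge\I(\tau(q))$, with equality for half-spaces.

The inequality translates into an estimate on Cauchy transforms on the whole upper half-plane. We deduce that if $F=F^*\in\M$ is $L$-Lipschitz and not a scalar, then $\mu_F$ is the image of the semicircle law under an $L$-Lipschitz map. Its support is an interval $[\alpha,\beta]$, on which its density satisfies
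\[
\rho_F(t)\ge\frac{\sqrt{(t-\alpha)(\beta-t)}}{2\pi L^2}.
\]
Thus no polynomial in semicircular variables and no Wigner integral has a cusp, or an edge flatter than a square root. For $m\times m$ pencils, gaps and cusps can occur only at the quantiles $k/m$. The scalar statement extends to all unitarily invariant, strongly log-concave multi-matrix models, in analogy with the theorem of Bakry and Ledoux \cite{BL96}. To our knowledge these results are new. The functional inequalities for $\E$ in \cite{Bia97,Boz99} are of hypercontractive and Sobolev type.

Our second result concerns universality. Let $Q$ be a Chebyshev sum of degree $r$ in bounded free variables $x$, with maximal influence $\iota$. Deya and Nourdin \cite{DN14} and Simone \cite{Sim15} proved that each fixed moment of such a sum is close to its semicircular counterpart when $\iota$ is small. The extension of Berry-Esseen bounds to Chebyshev sums is proposed in \cite{BM21} as a future project. We prove in Theorem \ref{thm:invariance} that, for $r\geq 2$,
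\[
\Delta(\mu_{Q(x)},\mu_{Q(s)})\le C\sqrt r\,(K^2\iota)^{1/(2r)},
\]
where $\Delta$ is the Kolmogorov distance, $K$ bounds the variables and $C$ is universal. The exponent is optimal for every $r\ge2$. For independent variables, \cite{MOO10} obtained the exponent $1/(8r)$; for the linear free case see \cite{Kar07,MS26}. The isoperimetric inequality also lets us compare all quantiles, and hence the spectra, with an exponent that does not depend on $r$.

The proof of the main inequality rests on an identity for the Hankel operator $H_a$ formed by the Wick coefficients of $a\in\M$:
\[
\Tr(H_aH_bH_c)=\tau(abc).
\]
It allows us to compute both the modulus and the argument of a regularized determinant, and the inequality compares the two. The idea of recovering $\tau$ from a Hilbert space trace comes from Connes' proof that the reduced $C^*$-algebra of a free group has no nontrivial projections \cite{Con85}; see also \cite{ASS94}. Hankel operators were used for semicircular families in \cite{Miy}, to characterize rationality. For the invariance principle we replace the Lindeberg method of \cite{DN14,Sim15,BM21} by an approximate intertwining of Hilbert spaces, based on the decomposition of reduced words used in \cite{RX06}.

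Section \ref{sec:prelim} fixes the notation. The isoperimetric results are stated in Section \ref{sec:iso} and the invariance principle in Section \ref{sec:inv}. After three lemmas in Section \ref{sec:lemmas}, we prove them in Sections \ref{sec:proof-iso} and \ref{sec:proof-inv}. Appendix \ref{sec:smallball} contains an auxiliary small ball estimate.

\section{Preliminaries and notations}\label{sec:prelim}

\subsection{Cauchy transforms and distances}

For a probability measure $\mu$ on $\R$, let $\F_\mu$ be its cumulative distribution function and $\rho_\mu=\F_\mu'$ the density of its absolutely continuous part. For $z=t+\ii\epsilon$ with $\epsilon>0$, we put
\[
\G_\mu(z)=\int\frac{\dd\mu(\lambda)}{z-\lambda},\qquad h_\mu(z)=-\Im\G_\mu(z),\qquad \theta_z(\lambda)=\arg(\lambda-\bar z)\in(0,\pi).
\]
Then
\begin{equation}\label{eq:thetaz}
e^{2\ii\theta_z(\lambda)}=\frac{\lambda-\bar z}{\lambda-z}\qquad\text{and}\qquad\int\sin^2\theta_z\dd\mu=\epsilon\, h_\mu(z).
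\end{equation}
As $\epsilon\searrow0$, $\theta_z(\lambda)$ tends to $\pi$ for $\lambda<t$ and to $0$ for $\lambda>t$. By Fatou's theorem, $h_\mu(t+\ii\epsilon)\to\pi\rho_\mu(t)$ for almost every $t$. If $\mu=\mu_F$ is the distribution of a selfadjoint operator $F$, we write $\F_F$, $\rho_F$, $\G_F$ and $h_F$.

Besides the Kolmogorov distance $\Delta(\mu,\nu)=\sup_t|\F_\mu(t)-\F_\nu(t)|$, we use
\[
d_\infty(\mu,\nu)=\inf\{\eta>0\mid \F_\mu(t)\le\F_\nu(t+\eta)\text{ and }\F_\nu(t)\le\F_\mu(t+\eta)\text{ for all }t\}.
\]
It dominates the L\'evy distance, all Wasserstein distances, and the Hausdorff distance of the supports.

Let $\sigma$ be the semicircle law on $[-2,2]$ and $\Phi=\F_\sigma$. For $0\le\theta\le\pi$ we have $\Phi(-2\cos\theta)=\V(\theta)$, and hence
\begin{equation}\label{eq:Phi}
\Phi'\big(\Phi^{-1}(t)\big)=\tfrac1\pi\sqrt{\I(t)}\qquad(0<t<1).
\end{equation}
Note that $\V$ is an odd increasing homeomorphism of $\R$ with $\V(\theta+\pi)=\V(\theta)+1$. So $\I$ is well defined, continuous, even and $1$-periodic.

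\subsection{Semicircular families}

Let $\Lambda$ be a finite or countable alphabet. For a word $w$ over $\Lambda$, we write $|w|$ for its length and $\bar w$ for its reversal. The full Fock space $\Fock$ has an orthonormal basis $(e_w)$ indexed by the words. Let $\Omega=e_\emptyset$, and let $P$ be the projection onto $\C\Omega$. The left and right creation operators are given by $\ell_ie_w=e_{iw}$ and $\ell_i'e_w=e_{wi}$. The operators $s_i=\ell_i+\ell_i^*$ form a free semicircular family. They generate a von Neumann algebra $\M$ with faithful trace $\tau=\langle\,\cdot\,\Omega,\Omega\rangle$, and $L^2(\M)=\Fock$.

The Wick word $W_w$ is the polynomial in $s$ with $W_w\Omega=e_w$. It has degree $|w|$ and satisfies $W_w^*=W_{\bar w}$ and
\begin{equation}\label{eq:Wick}
W_we_{w'}=\sum_{w=u\bar v,\ w'=vu'}e_{uu'} .
\end{equation}
We will use Bo\.zejko's inequality \cite{Boz99,BS98},
\begin{equation}\label{eq:Bozejko}
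\Big\|\sum_{|w|=k}\xi_wW_w\Big\|\le(k+1)\Big(\sum_{|w|=k}|\xi_w|^2\Big)^{1/2}.
\end{equation}

To cover matrix coefficients, we let $M_m(\M)$ act on $\C^m\otimes\Fock$, and keep the symbols $P$ and $\ell_i'$ for their amplifications. We use the \emph{unnormalized} trace $\tau_m=\Tr_m\otimes\tau$ and put $\|a\|_2^2=\tau_m(a^*a)$. Distributions $\mu_F$ refer to $\frac1m\tau_m$. The Wick coefficients of $a\in M_m(\M)$ are the matrices $\hat a(w)=(\id\otimes\tau)(W_w^*a)$. The $m\times m$ blocks of $a$ in the basis $(e_w)$ are
\begin{equation}\label{eq:entries}
a_{u',v'}=\sum_{u'=uw,\ v'=vw}\hat a(u\bar v).
\end{equation}
Indeed, both sides are normal in $a$, and they agree on Wick words by \eqref{eq:Wick}.

\subsection{Energy and Lipschitz constants}

Put $\partial_ia=[\ell_i'^*,a]$. This is a derivation with $\partial_is_j=\delta_{ij}P$. Under the isometry $a\otimes b\mapsto aPb$ from $L^2(\M)\otimes L^2(\M)$ to the Hilbert-Schmidt operators, it is therefore Voiculescu's free difference quotient. By \eqref{eq:entries}, $(\partial_ia)_{u,v}=\hat a(ui\bar v)$; in particular, $\partial_iW_w=\sum_{w=uiv}W_uPW_v$. The \emph{energy} of $a$ is
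\[
\E(a)=\sum_i\|\partial_ia\|_\HS^2=\sum_w|w|\,\|\hat a(w)\|_\HS^2 .
\]
Let $\D_m$ be the $*$-algebra of all $a\in M_m(\M)$ with $\E(a)<\infty$. Since $\partial_i(a^{-1})=-a^{-1}(\partial_ia)a^{-1}$, it is closed under the holomorphic functional calculus.

The \emph{Lipschitz constant} $\Lip(F)$ of $F\in M_m(\M)$ is the least $L\in[0,\infty]$ such that
\begin{equation}\label{eq:Lip}
\sum_i\|a(\partial_iF)b\|_\HS^2\le L^2\|a\|_2^2\|b\|_2^2\qquad\text{for all }a,b\in M_m(\M).
\end{equation}
This is a seminorm, and $\Lip(F)<\infty$ implies $F\in\D_m$. For $m=1$, it is at most the usual norm $\|\sum_i(\partial_iF)(\partial_iF)^*\|^{1/2}$ of the gradient in $\M\,\overline\otimes\,\M^{\mathrm{op}}$. In particular, $\Lip(\psi(s_1))\le\|\psi'\|_\infty$.

\section{The semicircular setting}\label{sec:iso}

We begin with the functional form of the isoperimetric inequality. For $\xi\in\ell^2(\Lambda)$, we write $s(\xi)=\sum_i\xi_is_i$.

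\begin{theorem}\label{thm:Bobkov}
For every selfadjoint $\theta\in\D_m$,
\begin{equation}\label{eq:Bobkov}
\I\big(\tau_m(\V(\theta))\big)\le\tau_m(\sin^2\theta)+\tfrac14\,\E(e^{2\ii\theta}).
\end{equation}
For $m=1$, equality holds if and only if $e^{2\ii\theta}$ is a scalar or
\[
e^{2\ii\theta}=(s(\xi)-\bar z)(s(\xi)-z)^{-1}
\]
for a real unit vector $\xi$ and some $z\in\C\setminus\R$.
\end{theorem}

The proof is postponed to Section \ref{sec:proof-iso}. If $q\in\D_m$ is a projection, the choice $\theta=\pi q$ gives $\tau_m(q)\in\Z$. Thus \eqref{eq:Bobkov} quantifies the absence of nontrivial projections of finite energy in $\M$.

For the same reason, the perimeter of a projection $q\in\M$ has to be defined by relaxation. We take the least energy of a transition layer in which the phase turns once around the circle:
\[
\Per(q)=\inf\Big\{\liminf_{n\to\infty}\tfrac14\E(e^{2\ii\theta_n})\ \Big|\ \theta_n=\theta_n^*\in\D_1,\ \|\theta_n-\pi q\|_2\to0\Big\}.
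\]

\begin{corollary}[Isoperimetric inequality]\label{cor:iso}
Every projection $q\in\M$ satisfies $\Per(q)\ge\I(\tau(q))$. Equality holds for the half-spaces $q=1_{(-\infty,t]}(s_1)$.
\end{corollary}

\begin{proof}
As $\V$ and $\sin^2$ are Lipschitz, $\tau(\V(\theta_n))\to\tau(q)$ and $\tau(\sin^2\theta_n)\to0$, so \eqref{eq:Bobkov} gives the inequality. For a half-space, take $\theta_n=\theta_z(s_1)$ with $z=t+\ii/n$. By \eqref{eq:thetaz},
\[
\partial_1e^{2\ii\theta_n}=(\bar z-z)(s_1-z)^{-1}P(s_1-z)^{-1},
\]
and the other derivatives vanish. Hence $\frac14\E(e^{2\ii\theta_n})=h_\sigma(z)^2$, which tends to $\I(\Phi(t))$ by \eqref{eq:Phi}.
\end{proof}

\subsection{Lipschitz functions}

The next theorem is the free form of sharp Gaussian concentration.

\begin{theorem}\label{thm:contraction}
Let $F=F^*\in M_m(\M)$ and $\Lip(F)\le L$, where $0<L<\infty$. Then $\mu=\mu_F$ has the following properties.
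\begin{enumerate}
\item\label{it:Cauchy} For all $z=t+\ii\epsilon$ with $\epsilon>0$,
\begin{equation}\label{eq:Cauchy-iso}
\I\Big(m\int\V(\theta_z)\dd\mu\Big)\le m\,\epsilon\,h_\mu(z)+L^2m^2h_\mu(z)^2 .
\end{equation}
\item\label{it:density} For almost every $t$, we have $\pi Lm\,\rho_\mu(t)\ge\sqrt{\I(m\F_\mu(t))}$.
\item\label{it:bands} There are nondecreasing $L$-Lipschitz functions $\psi_1,\dots,\psi_m$ on $[-2,2]$ such that $\psi_k(2)\le\psi_{k+1}(-2)$ and $\mu=\frac1m\sum_{k}(\psi_k)_*\sigma$.
\item\label{it:sqrt} If $m=1$, the support of $\mu$ is an interval $[\alpha,\beta]$ of length at most $4L$, and
\[
\rho_\mu(t)\ge\frac{\sqrt{(t-\alpha)(\beta-t)}}{2\pi L^2}\qquad\text{for almost every }t\in[\alpha,\beta].
\]
\end{enumerate}
\end{theorem}

For $m=1$ and $F=Ls_1$, all these bounds are equalities. The theorem applies to both classes of test functions, with constants that do not involve the number of variables.

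\begin{corollary}\label{cor:test}
The conclusions of Theorem \ref{thm:contraction} hold for nonscalar selfadjoint $F$ in the following cases.
\begin{enumerate}
\item $F=A_0\otimes1+\sum_{i=1}^dA_i\otimes s_i$ with hermitian $A_i\in M_m(\C)$, and $L\geq\|\sum_{i\geq1}A_i^2\|^{1/2}$.
\item $F=\sum_{n=0}^rF_n\in\M$ with $F_n=\sum_{|w|=n}\hat F(w)W_w$, and $L=\sum_{n=1}^r\binom{n+2}{3}\|F_n\|_2$. This includes all polynomials in $s$ and all finite sums of Wigner integrals.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Here $\partial_iF=A_i\otimes P$. With $B=(\id\otimes\tau)(a^*a)$ and $B'=(\id\otimes\tau)(bb^*)$, the left side of \eqref{eq:Lip} is
\[
\sum_i\Tr_m(BA_iB'A_i)\le\Big\|\sum_iA_i^2\Big\|\Tr_m(B)\Tr_m(B').
\]

(ii) We have $\partial_iF_n=\sum_{j+k=n-1}\sum_{|u|=j,|v|=k}\hat F(uiv)W_uPW_v$. By \eqref{eq:Bozejko}, the linear maps $e_u\mapsto aW_u$ and $e_v\mapsto W_vb$ into $L^2(\M)$ have norms at most $(j+1)\|a\|_2$ and $(k+1)\|b\|_2$. Taking their tensor product, we see that the term of bidegree $(j,k)$ contributes at most $(j+1)(k+1)\|F_n\|_2$ to $\Lip(F_n)$. These coefficients add up to $\binom{n+2}{3}$.
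\end{proof}

\subsection{Log-concave matrix models}

Let $\bH_N$ be the space of hermitian $N\times N$ matrices. We use the norm $\|A\|_2^2=\tr_N(A^*A)$, with $\tr_N$ the normalized trace, and $\|X\|_2^2=\sum_i\|X_i\|_2^2$ on $\bH_N^d$. The law $\gamma_N$ of $d$ independent GUE matrices has density proportional to $\exp(-N^2\|X\|_2^2/2)$. A map on $\bH_N^d$ is called \emph{invariant}, respectively \emph{equivariant}, if it is so under simultaneous unitary conjugation.

\begin{theorem}\label{thm:matrices}
Fix $d$ and $L>0$. Let $X^N$ have law $e^{-R_N}\dd\gamma_N$, where $R_N:\bH_N^d\to\R$ is convex and invariant. Let $\Psi_N:\bH_N^d\to\bH_N$ be equivariant and $L$-Lipschitz for $\|\cdot\|_2$. Suppose that a probability measure $\mu$ is a weak limit point of the expected eigenvalue distributions of $\Psi_N(X^N)$. Then $\mu$ satisfies \ref{it:Cauchy}--\ref{it:sqrt} of Theorem \ref{thm:contraction} with $m=1$.
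\end{theorem}

\begin{remark}
If the operator norms of the $X_i^N$ are bounded by a constant with probability tending to one, the theorem applies to every selfadjoint polynomial in $X^N$. Indeed, truncating the eigenvalues of each $X_i^N$ at that constant is equivariant and $1$-Lipschitz, and it makes the polynomial globally Lipschitz. No smallness or analyticity of $R_N$ is required.
\end{remark}

\section{The invariance principle for Chebyshev sums}\label{sec:inv}

Let $\A_1,\dots,\A_n$ be free von Neumann subalgebras of a tracial $W^*$-probability space $(\A,\varphi)$. Let $\Lambda=\Lambda_1\sqcup\dots\sqcup\Lambda_n$ be a finite alphabet; the letters in $\Lambda_j$ have \emph{colour} $j$. For each $j$, let $(x_i)_{i\in\Lambda_j}$ be a centered orthonormal family of selfadjoint elements of $\A_j$ such that
\[
\Big\|\sum_{i\in\Lambda_j}\xi_ix_i\Big\|\le K\Big(\sum_{i\in\Lambda_j}|\xi_i|^2\Big)^{1/2}\qquad\text{for all }\xi_i\in\C .
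\]
Necessarily $K\geq 1$. A word is \emph{alternating} if adjacent letters have different colours. For $w=i_1\cdots i_k$, we put $x_w=x_{i_1}\cdots x_{i_k}$.

Let $f$ be a function on words, supported on the alternating words of lengths $1,\dots,r$, with $f(\bar w)=\overline{f(w)}$ and $\sum_w|f(w)|^2=1$. We compare
\[
Q(x)=\sum_wf(w)x_w\qquad\text{with}\qquad Q(s)=\sum_wf(w)s_w=\sum_wf(w)W_w .
\]
The \emph{influence} $\Inf_j$ is the sum of $|f(w)|^2$ over the words containing a letter of colour $j$, and $\iota=\max_j\Inf_j$.

One letter per colour gives homogeneous sums, and taking for the $x_i$ orthonormal polynomials in free variables gives Chebyshev sums. In fact, every nonscalar selfadjoint polynomial in bounded free variables has this form after centering and scaling.

\begin{theorem}\label{thm:invariance}
There is a universal constant $C$ such that, for $r\ge2$,
\begin{equation}\label{eq:Kolmogorov}
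\Delta(\mu_{Q(x)},\mu_{Q(s)})\le C\sqrt r\,(K^2\iota)^{1/(2r)} .
\end{equation}
Moreover, if $K^2\iota\le1$, then for every $r\ge1$,
\begin{equation}\label{eq:quantiles}
d_\infty(\mu_{Q(x)},\mu_{Q(s)})\le 11\,r^3(K^2\iota)^{1/4}.
\end{equation}
\end{theorem}

\begin{proposition}\label{prop:optimal}
Let $r\ge2$. For all large $n$, there is a sum $Q$ as above in $n$ free, identically distributed variables with $K=2$ such that $\iota\le C_r/n$ and
\[
\Delta(\mu_{Q(x)},\mu_{Q(s)})\ge c_r\,n^{-1/(2r)} .
\]
Here $c_r,C_r>0$ depend only on $r$.
\end{proposition}

Both proofs are given in Section \ref{sec:proof-inv}. We do not claim that the exponent in \eqref{eq:quantiles} is optimal. We also leave open the free analogue of Borell's theorem on noise stability, which is the other ingredient in the applications of \cite{MOO10}.

\section{Useful lemmas and estimates}\label{sec:lemmas}

Let $\Theta(a)=\sum_i\ell_i'a\ell_i'^*$. This is a $*$-homomorphism on the bounded operators on $\C^m\otimes\Fock$, and $\Theta(1)=1-P$. For $a\in M_m(\M)$, we define
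\[
H_a=a-\Theta(a).
\]
Note that $H_a^*=H_{a^*}$ and $H_1=P$.

\begin{lemma}\label{lem:Hankel}
We have $\|H_a\|_\HS^2=\|a\|_2^2+\E(a)$. For all $a,b,c\in\D_m$,
\begin{equation}\label{eq:cubic}
\Tr(H_aH_bH_c)=\tau_m(abc).
\end{equation}
\end{lemma}

\begin{proof}
The block $\Theta(a)_{u',v'}$ equals $a_{u,v}$ if $u'=ui$ and $v'=vi$ for some letter $i$, and it vanishes otherwise. It thus consists of the terms with $w\neq\emptyset$ in \eqref{eq:entries}. Therefore
\[
(H_a)_{u,v}=\hat a(u\bar v).
\]
A word of length $k$ has $k+1$ factorizations $u\bar v$, which gives the first claim. Using \eqref{eq:entries} for all three factors, we obtain
\begin{align*}
\tau_m(abc)&=\sum_{u',v'}\Tr_m\big(a_{\emptyset,u'}\,b_{u',v'}\,c_{v',\emptyset}\big)
=\sum_{u,v,w}\Tr_m\big(\hat a(\bar w\bar u)\,\hat b(u\bar v)\,\hat c(vw)\big)\\
&=\sum_{u,v,w}\Tr_m\big((H_a)_{\bar w,u}(H_b)_{u,v}(H_c)_{v,\bar w}\big).
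\end{align*}
The sums converge absolutely, because the three Hankel matrices remain Hilbert-Schmidt when their entries are replaced by absolute values.
\end{proof}

\begin{remark}
The lemma already gives a sharp Sobolev inequality. For $a=a^*\in\D_1$, we have $\|H_{|a|}\|_\HS=\||a|-|\Theta(a)|\|_\HS\le\|H_a\|_\HS$. Hence $\tau(|a|^3)=\Tr(H_{|a|}^3)\le\|H_a\|_\HS^3$, that is,
\[
\|a\|_3^2\le\|a\|_2^2+\E(a).
\]
Equality holds for $a=(t-s_1)^{-1}$ with $t>2$, where $H_a$ is positive of rank one.
\end{remark}

\begin{lemma}\label{lem:subadditive}
The function $\I$ is strictly concave on $[0,1]$. For every absolutely convergent real series,
\[
\I\Big(\sum_jt_j\Big)\le\sum_j\I(t_j).
\]
If the right side is finite, equality holds if and only if at most one $t_j$ is not an integer.
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:profile} gives $\I'(\V(\theta))=\pi\cot\theta$, which is strictly decreasing on $(0,\pi)$. Let $t_1,t_2\in(0,1)$. If $t_1+t_2\le1$, strict concavity and $\I(0)=0$ give $\I(t_1+t_2)<\I(t_1)+\I(t_2)$. Otherwise, we apply this to $1-t_1$ and $1-t_2$ and use that $\I$ is even and periodic. The general statement follows by periodicity, induction and continuity.
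\end{proof}

\begin{lemma}\label{lem:contraction}
If a probability measure $\mu$ on $\R$ satisfies \eqref{eq:Cauchy-iso} for all $z$, then it satisfies \ref{it:density}--\ref{it:sqrt} of Theorem \ref{thm:contraction}.
\end{lemma}

\begin{proof}
If $t$ is not an atom, then $\int\V(\theta_z)\dd\mu\to\F_\mu(t)$ as $\epsilon\searrow0$. Together with Fatou's theorem, this gives \ref{it:density}.

The distribution functions $\F_k=\min\{1,(m\F_\mu-k+1)_+\}$, $k=1,\dots,m$, have average $\F_\mu$. On the interval where $0<\F_k<1$, the function $\Phi^{-1}\circ\F_k$ is nondecreasing. By \ref{it:density} and \eqref{eq:Phi}, its derivative there is at least $1/L$ almost everywhere. Put
\[
\psi_k(\lambda)=\inf\{t\mid\F_k(t)\ge\Phi(\lambda)\}\qquad(-2<\lambda<2).
\]
Then $(\psi_k)_*\sigma$ has distribution function $\F_k$. Let $\lambda<\lambda'$. On the open interval between $\psi_k(\lambda)$ and $\psi_k(\lambda')$, the function $\Phi^{-1}\circ\F_k$ takes values in $[\lambda,\lambda']$. The increment of a monotone function dominates the integral of its derivative, so $\psi_k(\lambda')-\psi_k(\lambda)\le L(\lambda'-\lambda)$. Extending $\psi_k$ by continuity proves \ref{it:bands}.

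For $m=1$, the support is $[\alpha,\beta]=\psi_1([-2,2])$. For $t\in(\alpha,\beta)$, the point $\lambda=\Phi^{-1}(\F_\mu(t))$ satisfies $\psi_1(\lambda)=t$. Hence $t-\alpha\le L(2+\lambda)$ and $\beta-t\le L(2-\lambda)$. Since \ref{it:density} reads $\rho_\mu(t)\ge\sqrt{4-\lambda^2}/(2\pi L)$, we obtain \ref{it:sqrt}.
\end{proof}

\section{Proof of the semicircular setting}\label{sec:proof-iso}

We recall the regularized determinant \cite[Chapter IV]{GK69}. If $\Gamma-1$ is Hilbert-Schmidt and $\Gamma$ has eigenvalues $\lambda_j$, then $\det_2\Gamma=\prod_j\lambda_je^{1-\lambda_j}$. Along a path of such invertible operators that is $C^1$ in Hilbert-Schmidt norm,
\begin{equation}\label{eq:det2}
\frac{\mathrm d}{\mathrm dt}\log{\det}_2\,\Gamma_t=\Tr\big(\dot\Gamma_t(\Gamma_t^{-1}-1)\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:Bobkov}]
For $0\le t\le1$, put
\[
Z_t=e^{2\ii t\theta},\qquad \widetilde Z_t=e^{2\ii t\Theta(\theta)}=\Theta(Z_t)+P,\qquad \Gamma_t=Z_t\widetilde Z_t^*,\qquad b_t=Z_t-1 .
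\]
Then $b_t\in\D_m$ and $Z_t-\widetilde Z_t=H_{b_t}$. The operators $\Gamma_t$ are unitary, $\Gamma_0=1$, and $\dot\Gamma_t=2\ii Z_tH_\theta\widetilde Z_t^*$ is continuous in Hilbert-Schmidt norm. Write the eigenvalues of $\Gamma_1$ as $e^{2\ii\vartheta_j}$ with $\vartheta_j\in(-\frac\pi2,\frac\pi2]$.

\medskip
\noindent\textbf{Proof of \eqref{eq:Bobkov}.}
Since $\Gamma_1-1=H_{b_1}\widetilde Z_1^*$ and $b_1^*b_1=4\sin^2\theta$, Lemma \ref{lem:Hankel} gives
\begin{equation}\label{eq:modulus}
\sum_j\sin^2\vartheta_j=\tfrac14\|H_{b_1}\|_\HS^2=\tau_m(\sin^2\theta)+\tfrac14\E(e^{2\ii\theta}).
\end{equation}
By \eqref{eq:det2},
\[
\frac{\mathrm d}{\mathrm dt}\log{\det}_2\,\Gamma_t=2\ii\Tr\big(H_\theta(1-\widetilde Z_t^*Z_t)\big).
\]
Now $H_\theta$ is selfadjoint and $2-\widetilde Z_t^*Z_t-Z_t^*\widetilde Z_t=H_{b_t}^*H_{b_t}$. Taking imaginary parts and using \eqref{eq:cubic}, we find
\[
\frac{\mathrm d}{\mathrm dt}\arg{\det}_2\,\Gamma_t=\Tr(H_\theta H_{b_t^*}H_{b_t})=4\,\tau_m\big(\theta\sin^2(t\theta)\big)=2\pi\frac{\mathrm d}{\mathrm dt}\tau_m\big(\V(t\theta)\big).
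\]
On the other hand, the argument of $\det_2\Gamma_1$ is $\sum_j(2\vartheta_j-\sin2\vartheta_j)=2\pi\sum_j\V(\vartheta_j)$ modulo $2\pi$. Therefore
\begin{equation}\label{eq:argument}
\sum_j\V(\vartheta_j)\equiv\tau_m(\V(\theta))\pmod{\Z}.
\end{equation}
By Lemma \ref{lem:subadditive},
\[
\I\big(\tau_m(\V(\theta))\big)\le\sum_j\I(\V(\vartheta_j))=\sum_j\sin^2\vartheta_j ,
\]
and \eqref{eq:modulus} completes the proof.

\medskip
\noindent\textbf{The case of equality.}
Let $m=1$ and $b=b_1$. By Lemma \ref{lem:subadditive}, equality holds if and only if at most one $\vartheta_j$ is nonzero, that is, $H_b$ has rank at most one.

Suppose this is so and $b\neq0$. Then $\hat b(uv)$ is the product of a function of $u$ and a function of $v$. Taking $u$ or $v$ empty shows that $c=\hat b(\emptyset)\ne0$ and $c\,\hat b(uv)=\hat b(u)\hat b(v)$. So $\hat b(i_1\cdots i_k)=c\,\zeta_{i_1}\cdots\zeta_{i_k}$ for some $\zeta\in\ell^2(\Lambda)$. Applying $s(\zeta)$ to $b\Omega$ gives
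\[
\Big(1+\sum_i\zeta_i^2-s(\zeta)\Big)\,b=c .
\]
If $\zeta=0$, then $b$ is a scalar. Otherwise $s(\zeta)$ is normal, because $b$ is. Then $s(\Re\zeta)$ and $s(\Im\zeta)$ commute, which forces $\zeta$ to be a multiple of a real unit vector $\xi$. Hence $1+b=(s(\xi)-z')(s(\xi)-z)^{-1}$ with $z'\ne z$, and unitarity gives $z'=\bar z$.

Conversely, $(z-s(\xi))^{-1}$ has the Wick coefficients $\G_\sigma(z)^{k+1}\xi_{i_1}\cdots\xi_{i_k}$. So $H_b$ has rank at most one in all the listed cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:contraction}]
We apply \eqref{eq:Bobkov} to $\theta=\theta_z(F)$. It belongs to $\D_m$, since $\theta_z$ is real analytic. With $G=(F-z)^{-1}$, we have $e^{2\ii\theta}=1+2\ii\epsilon G$ and $\|G\|_2^2=mh_F(z)/\epsilon$. By \eqref{eq:Lip},
\[
\tfrac14\E(e^{2\ii\theta})=\epsilon^2\sum_i\|G(\partial_iF)G\|_\HS^2\le L^2m^2h_F(z)^2 .
\]
Together with \eqref{eq:thetaz}, this proves \eqref{eq:Cauchy-iso}. The rest is Lemma \ref{lem:contraction}.
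\end{proof}

\subsection{Application to matrix models: proof of Theorem \ref{thm:matrices}}

Here $\Lambda=\{1,\dots,d\}$. We regard polynomials in $s$, such as $W_w$, also as maps on $\bH_N^d$. For $a:\bH_N^d\to M_N(\C)$, put $\|a\|_N^2=\int\|a\|_2^2\dd\gamma_N$. Let $\Pi_k$ be the orthogonal projection onto the polynomial maps of degree at most $k$. For Lipschitz $a$, with differential $Da$, the Hermite expansion gives
\begin{equation}\label{eq:EN}
\E_N(a):=N^{-2}\int\|Da\|_\HS^2\dd\gamma_N=\sum_{k\ge1}k\,\|(\Pi_k-\Pi_{k-1})a\|_N^2 .
\end{equation}
If $a$ is $L'$-Lipschitz, then $\E_N(a)\le dL'^2$.

\begin{lemma}\label{lem:limit}
Let $a_N:\bH_N^d\to M_N(\C)$ be equivariant, uniformly bounded in operator norm, and uniformly Lipschitz. Suppose that $\hat a(w)=\lim_N\int\tr_N(W_w^*a_N)\dd\gamma_N$ exists for all $w$, and put $a^{(k)}=\sum_{|w|\le k}\hat a(w)W_w$. Then
\[
\sum_w|w|\,|\hat a(w)|^2\le\liminf_N\E_N(a_N)\qquad\text{and}\qquad\lim_{k\to\infty}\limsup_N\|a_N-a^{(k)}\|_N=0 .
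\]
\end{lemma}

\begin{proof}
By the Gaussian Poincar\'e inequality, $\tr_N(W_w^*a_N)$ and $\tr_N(W_w^*W_v)$ have variance $O(N^{-2})$. They therefore converge in $L^2(\gamma_N)$ to $\hat a(w)$ and, by Voiculescu's theorem \cite{Voi91}, to $\delta_{wv}$.

Fix $k$ and put $c_N=\Pi_k(a_N-a^{(k)})=\Pi_ka_N-a^{(k)}$. This is an equivariant polynomial map of degree at most $k$. By Procesi's theorem \cite{Pro76}, such maps are generated by the coordinate matrices and the traces of their products. Hence $c_N=\sum_{|w|\le k}\zeta_wW_w$, with scalar polynomials $\zeta_w$ of degree at most $k$. Gaussian hypercontractivity gives $\|\zeta_w\|_{L^4}\le C_k\|\zeta_w\|_{L^2}$, uniformly in $N$. By H\"older's inequality,
\[
\|c_N\|_N^2=\sum_{w,v}\int\overline{\zeta_w}\zeta_v\tr_N(W_w^*W_v)\dd\gamma_N=(1+o(1))\sum_w\|\zeta_w\|_{L^2}^2 .
\]
On the other hand,
\[
\|c_N\|_N^2=\sum_w\int\overline{\zeta_w}\,\tr_N\big(W_w^*(a_N-a^{(k)})\big)\dd\gamma_N\le o(1)\sum_w\|\zeta_w\|_{L^2}.
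\]
Thus $\|c_N\|_N\to0$, and in particular $\|\Pi_ka_N\|_N^2\to\sum_{|w|\le k}|\hat a(w)|^2$. Both claims now follow from \eqref{eq:EN}, which also gives $\|a_N-\Pi_ka_N\|_N^2\le\E_N(a_N)/k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matrices}]
By Caffarelli's theorem \cite{Caf00}, the optimal transport map from $\gamma_N$ to $e^{-R_N}\dd\gamma_N$ is $1$-Lipschitz when $R_N$ is convex. By uniqueness, it is equivariant. Composing $\Psi_N$ with it, we may assume that $X^N$ has law $\gamma_N$. We pass to a subsequence along which the expected eigenvalue distributions converge to $\mu$.

Fix $z=t+\ii\epsilon$ and put $\theta_N=\theta_z(\Psi_N)$ and $Z_N=e^{2\ii\theta_N}$. These maps are equivariant, uniformly bounded and uniformly Lipschitz. The differential of $A\mapsto1+2\ii\epsilon(A-z)^{-1}$ at $A\in\bH_N$ has squared Hilbert-Schmidt norm $4N^2h_A(z)^2$. By the chain rule and the Poincar\'e inequality,
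\begin{equation}\label{eq:ZN}
\E_N(Z_N)\le4L^2\int h_{\Psi_N}(z)^2\dd\gamma_N\longrightarrow4L^2h_\mu(z)^2 .
\end{equation}

Along a further subsequence, Lemma \ref{lem:limit} applies to $\theta_N$. It yields a selfadjoint element $\theta=\lim_k\theta^{(k)}$ of $L^2(\M)$ with finite energy. For every bounded Lipschitz function $g$ and every word $w$, we claim that
\begin{equation}\label{eq:transfer}
\tau\big(W_w^*g(\theta)\big)=\lim_N\int\tr_N\big(W_w^*g(\theta_N)\big)\dd\gamma_N .
\end{equation}
With the polynomial $\theta^{(k)}$ in place of both $\theta$ and $\theta_N$, this follows from Voiculescu's theorem, the tail bounds for GUE norms, and polynomial approximation of $g$. We then let $k\to\infty$, using Lemma \ref{lem:limit} and the inequality $\|g(a)-g(b)\|_2\le\|g'\|_\infty\|a-b\|_2$ for selfadjoint $a,b$.

Taking $w=\emptyset$ in \eqref{eq:transfer} shows that $\theta$ has distribution $(\theta_z)_*\mu$. So $\theta$ is bounded and lies in $\D_1$. Taking $g(\lambda)=e^{2\ii\lambda}$ shows that the limiting coefficients of $Z_N$ are those of $e^{2\ii\theta}$. By Lemma \ref{lem:limit} and \eqref{eq:ZN}, $\E(e^{2\ii\theta})\le4L^2h_\mu(z)^2$. Now \eqref{eq:Bobkov} and \eqref{eq:thetaz} give \eqref{eq:Cauchy-iso} with $m=1$, and Lemma \ref{lem:contraction} finishes the proof.
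\end{proof}

\section{Proof of the invariance principle}\label{sec:proof-inv}

We may assume that each $\A_j$ is generated by $(x_i)_{i\in\Lambda_j}$ and that $\A$ is generated by the $\A_j$. We enlarge each $\Lambda_j$ so that the $x_i$ form an orthonormal basis of $L^2(\A_j)\ominus\C1$ consisting of selfadjoint elements of $\A_j$. The new letters do not occur in $f$. By freeness, the $x_w$ with $w$ alternating form an orthonormal basis of $L^2(\A)$. Let $J:L^2(\A)\to\Fock$ be the isometry $x_w\mapsto e_w$, so that $J1=\Omega$. We abbreviate $X=Q(x)$ and $S=Q(s)$.

\subsection{Approximate intertwining}

\begin{lemma}\label{lem:intertwine}
We have $\|SJ-JX\|\le\delta:=r(r+1)K\sqrt\iota$.
\end{lemma}

\begin{proof}
Let $w$ and $w'$ be alternating. By \eqref{eq:Wick}, $W_we_{w'}$ is the sum of $e_{uu'}$ over all splittings $w=u\bar v$, $w'=vu'$.

For letters of equal colour, write $x_ix_{i'}=\delta_{ii'}+(x_ix_{i'})^\circ$, where $\circ$ denotes centering. Iterating this identity writes $x_wx_{w'}$ as a sum over the same splittings. If $uu'$ is alternating, the splitting contributes $x_{uu'}$. Otherwise $u=u_0i$ and $u'=i'u_1$ with $i,i'$ of equal colour, and it contributes $x_{u_0}(x_ix_{i'})^\circ x_{u_1}$.

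Only splittings of the second kind survive in $SJ-JX$. Sorting them by $p=|u_0|$, $l=|v|$ and the colour $j$ of $i$, we get
\[
SJ-JX=\sum_{p+l<r}\ \sum_{j=1}^n(A_{p,l,j}-B_{p,l,j}).
\]
These operators vanish on all basis vectors except the $x_{vi'u_1}$ with $|v|=l$ and $i'\in\Lambda_j$, on which
\begin{align*}
A_{p,l,j}\,x_{vi'u_1}&=\sum_{|u_0|=p}\ \sum_{i\in\Lambda_j}f(u_0i\bar v)\,e_{u_0ii'u_1},\\
B_{p,l,j}\,x_{vi'u_1}&=\sum_{|u_0|=p}e_{u_0}\otimes J(y_{u_0,v}x_{i'})^\circ\otimes e_{u_1},\qquad y_{u_0,v}=\sum_{i\in\Lambda_j}f(u_0i\bar v)x_i .
\end{align*}
The first is a restriction of the scalar matrix $(f(u_0i\bar v))_{u_0i,v}$ tensored with an identity. Its norm is therefore at most $\Inf_j^{1/2}$. The second is a compression of the operator matrix $(y_{u_0,v})$ tensored with an identity. Its norm is at most $(\sum\|y_{u_0,v}\|^2)^{1/2}\le K\Inf_j^{1/2}$.

Fix $p$ and $l$. For different $j$, the operators $A_{p,l,j}-B_{p,l,j}$ have orthogonal supports, distinguished by the colour of letter $l+1$. They also have orthogonal ranges, distinguished by the colour of letter $p+1$. Their sum over $j$ thus has norm at most $(1+K)\sqrt\iota\le2K\sqrt\iota$. There are $r(r+1)/2$ pairs $(p,l)$.
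\end{proof}

\subsection{Proof of Theorem \ref{thm:invariance}}

\noindent\textbf{Proof of \eqref{eq:Kolmogorov}.}
Let $z=t+\ii\epsilon$. We have
\[
(z-S)^{-1}J-J(z-X)^{-1}=(z-S)^{-1}(SJ-JX)(z-X)^{-1}.
\]
Evaluating between $1$ and $\Omega$ and using Lemma \ref{lem:intertwine} gives
\[
|\G_S(z)-\G_X(z)|\le\frac\delta\epsilon\sqrt{h_S(z)h_X(z)} .
\]
For $\epsilon\ge\delta$, this implies $|h_X-h_S|\le\sqrt{h_Sh_X}$, and hence
\begin{equation}\label{eq:compare}
h_X(z)\le3h_S(z)\qquad\text{and}\qquad|\G_S(z)-\G_X(z)|\le\frac{2\delta}\epsilon h_S(z).
\end{equation}

For a probability measure $\mu$, put
\[
\F_\mu^\epsilon(t)=\frac1\pi\int\theta_{t+\ii\epsilon}\dd\mu\qquad\text{and}\qquad T_\mu(t)=\delta\int_\delta^\infty h_\mu(t+\ii\epsilon)\frac{\mathrm d\epsilon}\epsilon .
\]
Then $\partial_\epsilon\F_\mu^\epsilon(t)=-\frac1\pi\Re\G_\mu(t+\ii\epsilon)$, and $\F^\epsilon_\mu(t)\to\frac12$ as $\epsilon\to\infty$. Integrating \eqref{eq:compare} gives $|\F_X^\delta-\F_S^\delta|\le\frac2\pi T_S$. Moreover,
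\[
\frac1\pi\arctan\frac\delta{|\lambda-t|}\le\frac12\min\Big\{1,\frac\delta{|\lambda-t|}\Big\}\le\frac{2\delta}\pi\int_\delta^\infty\frac{\mathrm d\epsilon}{(\lambda-t)^2+\epsilon^2},
\]
so that $|\F_\mu-\F_\mu^\delta|\le\frac2\pi T_\mu$ for every $\mu$. Since $T_X\le3T_S$, we conclude that
\[
|\F_X(t)-\F_S(t)|\le4\,T_S(t).
\]

As $\|S-t\|_2\geq1$, Lemma \ref{lem:smallball} gives $\mu_S([t-\eta,t+\eta])\le46\sqrt r\,\eta^{1/r}$ for all $\eta>0$. With universal constants $C'$ and $C''$, it follows that
\[
h_S(t+\ii\epsilon)=\int_0^\infty\mu_S([t-\eta,t+\eta])\frac{2\epsilon\eta\dd\eta}{(\eta^2+\epsilon^2)^2}\le C'\sqrt r\,\epsilon^{1/r-1}
\]
and, for $r\geq2$, that $T_S\le C''\sqrt r\,\delta^{1/r}$. Since $(r(r+1))^{1/r}$ is bounded, this proves \eqref{eq:Kolmogorov}.

\medskip
\noindent\textbf{Proof of \eqref{eq:quantiles}.}
By Corollary \ref{cor:test}, Theorem \ref{thm:contraction} applies to $S$ with $L=r^{7/2}$. Put $\kappa=\arcsin\sqrt{\F_S}$. Concavity gives $\I(t)\ge2t(1-t)$ on $[0,1]$. So Theorem \ref{thm:contraction}\ref{it:density} yields
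\begin{equation}\label{eq:kappa}
\kappa'\ge\frac1{\sqrt2\,\pi L}\qquad\text{almost everywhere on }\{0<\F_S<1\}.
\end{equation}

Let $\eta=\delta+\sqrt{7L\delta}$, and consider the projections $p=1_{(-\infty,t]}(X)$ and $q=1_{(t+\eta,\infty)}(S)$. Then
\[
qJp=\int_0^\infty e^{-u(S-t)}q(SJ-JX)p\,e^{u(X-t)}\dd u ,
\]
so $\|qJp\|\le\delta/\eta<1$. We claim that
\begin{equation}\label{eq:shift}
\F_X(t)\le\F_S(t+\eta+7L\delta/\eta).
\end{equation}
This is clear if $p=0$ or if the right side equals $1$. Otherwise $q\neq0$. Also $q\ne1$, because $\|qJp\|<1$, and thus $\F_S(t+\eta)>0$.

The lines spanned by $J(p1)$ and $q\Omega$ form an angle of at least $\arccos(\delta/\eta)$. Their angles with $\Omega$ are $\frac\pi2-\arcsin\sqrt{\F_X(t)}$ and $\kappa(t+\eta)$. By the triangle inequality for angles and \eqref{eq:kappa},
\[
\arcsin\sqrt{\F_X(t)}\le\kappa(t+\eta)+\frac{\pi\delta}{2\eta}\le\kappa(t+\eta+7L\delta/\eta),
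\]
where we used $\pi^2/\sqrt2<7$. This proves \eqref{eq:shift}.

Applying \eqref{eq:shift} also to $-Q$, we get $d_\infty(\mu_X,\mu_S)\le\delta+6\sqrt{L\delta}$. For $K^2\iota\le1$, this is at most $11r^3(K^2\iota)^{1/4}$.\qed

\subsection{Proof of Proposition \ref{prop:optimal}}

Let $x_1,\dots,x_n$ be free, centered, and such that $x_j^2=1+x_j$. They take the values $(1\pm\sqrt5)/2$ and have variance one. Put $\eta=n^{-1/2}$, and let $Q_k(x)=\eta^k\sum_wx_w$, summed over the alternating words of length $k$. With $Y=Q_1(x)$, we have
\[
YQ_k=Q_{k+1}+\eta Q_k+a_kQ_{k-1},\qquad a_1=1,\quad a_k=1-\eta^2\ \ (k\ge2).
\]
Hence $Q_k(x)=p_{k,\eta}(Y)$ for a polynomial $p_{k,\eta}$. Let $U_k$ be the monic orthogonal polynomials of $\sigma$, with $U_{-1}=0$. The recursion shows that
\[
p_{k,\eta}(t)=U_k(t-\eta)+\eta U_{k-1}(t-\eta)+O(\eta^2)
\]
uniformly on $[-2,2]$. In the same way, $Q_k(-x)=p_{k,-\eta}(-Y)$.

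Write $(t+1)^r=\sum_kc_kU_k(t)$, and let $Q=\sum_kc_kQ_k$ and $p_\eta=\sum_kc_kp_{k,\eta}$. The variance of $Q$ tends to a positive constant and its influences are $O(1/n)$. Centering and scaling $Q$ does not affect Kolmogorov distances. Since $U_{k-1}(t)=\int\frac{U_k(t)-U_k(\lambda)}{t-\lambda}\dd\sigma(\lambda)$, we find
\[
p_{\pm\eta}(t)=(t+1)^r\pm\eta B(t)+O(\eta^2),
\]
where $B$ is a fixed polynomial with $B(-1)=\int(1+\lambda)^{r-1}\dd\sigma(\lambda)>0$.

Let $\eta$ be small and $t\in[-2,2]$. If $p_\eta(t)\le0<p_{-\eta}(t)$, then $|t+1|^r=O(\eta)$. This gives $B(t)\geq B(-1)/2$ and $p_\eta(t)>p_{-\eta}(t)$, a contradiction. On the other hand, $p_{-\eta}<0<p_\eta$ on an interval of length $c\,\eta^{1/r}$ around $-1$. Therefore
\[
\sigma\{p_{-\eta}\le0\}-\sigma\{p_\eta\le0\}\ge c'\eta^{1/r}.
\]
Both sets are unions of at most $r+1$ intervals, and $\Delta(\mu_{\pm Y},\sigma)=O(\eta)$ by the free Berry-Esseen theorem \cite{Kar07}. As $r\geq2$, we get $\Delta(\mu_{Q(x)},\mu_{Q(-x)})\ge\frac12c'\eta^{1/r}$ for large $n$. Both families $x$ and $-x$ are compared with the same $Q(s)$, so one of them satisfies the asserted bound.\qed

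\appendix

\section{A small ball estimate}\label{sec:smallball}

The following auxiliary bound plays the role that the Carbery-Wright inequality \cite{CW01} plays in \cite{MOO10}. The proof is a variant of the degree reduction in \cite{CS16,MSW17,BM18}, in which new spectral projections are chosen at every step.

\begin{lemma}\label{lem:smallball}
Let $F\neq0$ be a polynomial in $s$ of degree at most $r$, where $r\ge1$. Then, for all $\eta>0$,
\[
\mu_{|F|}([0,\eta])\le46\sqrt r\,(\eta/\|F\|_2)^{1/r}.
\]
\end{lemma}

\begin{proof}
Put $\|F\|_*^2=\sum_w36^{|w|}|\hat F(w)|^2$, $\gamma_0=1$ and $\gamma_k=\gamma_{k-1}/(26\sqrt{2k+1})$. We show by induction on $k$ that, for all $F$ of degree at most $k$ and all projections $q\in\M$,
\begin{equation}\label{eq:induction}
\|Fq\|_2\ge\gamma_k\,\tau(q)^{k+1/2}\|F\|_* .
\end{equation}
The case $k=0$ is clear, so let $k\geq 1$.

Let $\eta\ge0$, $e=1_{[0,\eta]}(|F|)$ and $e'=1_{[0,\eta]}(|F^*|)$, and assume that $t=\tau(e)=\tau(e')$ is positive. Then $\|Fe\|\le\eta$ and $\|e'F\|\le\eta$. Consider the state $\omega=\tau(e'\,\cdot\,)/t$ and the polynomials
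\[
b_i=\sum_{u,v}\hat F(uiv)\,\omega(W_u)\,W_v ,
\]
which have degree at most $k-1$. Right multiplication by $s_j$ on $L^2(\M)$ is $\ell_j'+\ell_j'^*$, and $[\ell_i^*,\ell_j'+\ell_j'^*]=\delta_{ij}P$. The Leibniz rule therefore gives
\[
t\,b_i=\ell_i^*(e'F)-(\ell_i^*e')F\qquad\text{in }L^2(\M).
\]
Multiplying by $e$ on the right and using $\sum_i\ell_i\ell_i^*\le1$, we get $(\sum_i\|b_ie\|_2^2)^{1/2}\le2\eta/\sqrt t$. By the induction hypothesis,
\[
\Big(\sum_i\|b_i\|_*^2\Big)^{1/2}\le\frac{2\eta}{\gamma_{k-1}t^k}.
\]

Define $\Xi_jF=\sum_{|u|=j}\sum_v\hat F(uv)\omega(W_u)W_v$ and $\Xi=\sum_{j\geq0}\Xi_j$. By \eqref{eq:Bozejko}, the vector $(\omega(W_u))_{|u|=j}$ has norm at most $j+1$. So $\Xi_j$ has norm at most $(j+1)6^{-j}$ for $\|\cdot\|_*$. Since $\Xi_0=\id$ and $\sum_{j\ge1}(j+1)6^{-j}<\frac12$, we obtain $\|F\|_*\le2\|\Xi F\|_*$. Moreover,
\[
\|\Xi F\|_*^2=|\omega(F)|^2+36\sum_i\|b_i\|_*^2\qquad\text{and}\qquad|\omega(F)|\le\eta .
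\]
Altogether,
\begin{equation}\label{eq:quantile}
\gamma_{k-1}\,\mu_{|F|}([0,\eta])^k\,\|F\|_*\le26\,\eta .
\end{equation}

Thus the $t$-quantile of $|F|$ is at least $\gamma_{k-1}t^k\|F\|_*/26$. Now $\|Fq\|_2^2$ is at least the integral of the squared quantiles over $[0,\tau(q)]$, which proves \eqref{eq:induction}. The lemma follows from \eqref{eq:quantile} with $k=r$, because $\|F\|_*\ge\|F\|_2$ and $26/\gamma_{r-1}\le(46\sqrt r)^r$.
\end{proof}

\end{document}
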